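\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbf{R}}
\newcommand{\wa}{\mathfrak{a}}
\newcommand{\wb}{\mathfrak{b}}
\newcommand{\wc}{\mathfrak{c}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{Global well-posedness and scattering at critical regularity for the defocusing, $\dot H^{s_c}$-critical, nonlinear Schr{\"o}dinger equation when $d = 2$ and $p \geq 9$ is odd}
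\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract:} Let $p \geq 9$ be an odd integer and let $s_c = 1 - \frac{2}{p-1}$. We prove that $iu_t + \Delta u = |u|^{p-1}u$ is globally well-posed for all data in the scale invariant space $\dot H^{s_c}(\R^2)$, and that the solution scatters if the data also lie in $L^2(\R^2)$. We assume no smallness, no symmetry, and no a priori bound on the critical norm. The main step shows that the energy truncated at frequency $\Lambda$ is almost conserved up to time $e^{\sqrt{\Lambda}}$. It rests on a long time Strichartz estimate that holds both on intervals and on arbitrary measurable sets of times.

\section{Introduction}

We consider the defocusing initial value problem on $\R^2$,
\begin{equation}\label{nls}
iu_t + \Delta u = F(u) = |u|^{2k}u, \qquad u(0,x) = u_0,
\end{equation}
where $k$ is a positive integer. We write $p = 2k+1$ for the degree of $F$. If $u$ solves (\ref{nls}), then so does
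\begin{equation}\label{scaling}
u^{\lambda}(t,x) = \lambda^{1/k} u(\lambda^2 t, \lambda x), \qquad \lambda > 0.
\end{equation}
This scaling preserves the $\dot H^{s}(\R^2)$ norm for
\[
s = s_c = 1 - \frac1k,
\]
and $s$ will always denote this number. The flow conserves the mass $\int |u|^2 dx$ and the energy
\[
E(u) = \int \Big( |\nabla u|^2 + \frac{1}{k+1}|u|^{2k+2} \Big) dx.
\]
When $k = 1$ the critical norm is given by the mass. When $k \geq 2$ no known conserved quantity is finite on all of $\dot H^s$.

\begin{definition}[Solution]
A solution on an interval $I \ni 0$ is a function $u \in C(I; \dot H^s) \cap L^{4k}_{t,loc}(I; L^{4k}_x)$ that satisfies Duhamel's formula. A global solution scatters in a space $X$ if $e^{-it\Delta}u(t)$ converges in $X$ as $t \to +\infty$ and as $t \to -\infty$.
\end{definition}

\begin{theorem}[Local well-posedness]\label{local}
Each $u_0 \in \dot H^s(\R^2)$ gives rise to a unique solution on a maximal open interval $I$. On compact subintervals, $u$ depends continuously on $u_0$ and $|\nabla|^s F(u) \in L^{4/3}_{t,x}$. If $\sup I < \infty$, then $\| u \|_{L^{4k}_{t,x}([0,\sup I) \times \R^2)} = \infty$, and likewise for $\inf I$. If also $u_0 \in L^2$, then $u \in C(I; H^s)$ and the mass is conserved.
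\end{theorem}

\emph{Proof:} This is the standard critical local theory. See \cite{CaWe}, and \cite{KM}, \cite{KV} for the argument in homogeneous spaces. $\Box$

\begin{conjecture}\label{conj}
The problem $(\ref{nls})$ is globally well-posed and scattering for every $u_0 \in \dot H^{s_c}(\R^2)$.
\end{conjecture}

Dodson \cite{D1} proved conjecture \ref{conj} for $k = 1$, after \cite{KTV} had treated radial data. We prove the following.

\begin{theorem}\label{main}
Let $k \geq 4$. For every $u_0 \in \dot H^{s_c}(\R^2)$ the solution to $(\ref{nls})$ is global. If $u_0 \in H^{s_c}(\R^2)$, then $u \in L^{4k}_{t,x}(\R \times \R^2)$ and $u$ scatters in $H^{s_c}(\R^2)$.
\end{theorem}

\textbf{Remark:} Two parts of conjecture \ref{conj} are not proved here. One is the pair of powers $p = 5, 7$. The other is scattering for data of infinite mass.

Earlier work on $0 < s_c < 1$ goes in three directions. The first assumes that the critical norm stays bounded and deduces scattering by concentration compactness. This began with \cite{KM}; see also \cite{Mur}, and \cite{Yu} for the quintic equation in the plane. The second replaces $\dot H^{s_c}$ by a smaller critical space modeled on $L^1$, see \cite{D2}.

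The third assumes extra regularity. Scattering in $H^1(\R^2)$ is due to \cite{Nak}, and it also follows from the interaction Morawetz estimates of \cite{PV} and \cite{CGT}. Below $H^1$ one uses the Fourier truncation method of \cite{Bo} or the I-method of \cite{CKSTT}; see \cite{MMSZ} for recent results. Su and Zhao \cite{SZ} reached every regularity above the critical one for the cubic equation in $\R^3$, and \cite{AC} did the same in the plane. For $k \geq 4$, theorem \ref{main} is the scale invariant endpoint of the latter result.

We also use an almost conserved energy. Let
\begin{equation}\label{modE}
\sigma = 1 - \frac3p, \qquad \E_{\Lambda}(u) = E(P_{\leq \Lambda} u) + \Lambda^{2 - 2\sigma} \| P_{> \Lambda} u \|_{\dot H^{\sigma}}^2.
\end{equation}
Note that $0 < \sigma < s$ when $k \geq 2$.

\begin{theorem}[Almost conservation law]\label{acl}
Let $k \geq 4$. There are positive constants $C_1$, $\eta$, $\Lambda_0$ with the following property. Suppose that $\Lambda \geq \Lambda_0$, $u_0 \in \dot H^s$, $\E_{\Lambda}(u_0) \leq 1$ and $\| P_{> \Lambda} u_0 \|_{\dot H^s} \leq \eta$. Then the solution exists for $|t| \leq e^{\sqrt{\Lambda}}$, and $\E_{\Lambda}(u(t)) \leq C_1$ for these $t$.
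\end{theorem}

The length of the time interval is the essential point. Truncate $u_0$ at frequency $N$ and rescale to unit energy. If $u_0$ has more than $s$ derivatives, the rescaled cutoff $\Lambda$ is a positive power of $N$, and it suffices to reach times that are large powers of $\Lambda$. If $u_0$ is only in $\dot H^s$, square summability of its dyadic pieces gives merely $\Lambda \gg (\log N)^{k/2}$, and only along a subsequence. The rescaled time is still about $N^2$. So a stretched exponential is needed.

\emph{Sketch of the proof of theorem \ref{acl}:} Following the long time Strichartz estimates of \cite{D1}, we show that the frequencies above $R$ behave like a free wave on intervals of a certain length $T(R)$. An induction that multiplies $R$ by a constant and $T(R)$ by a power of $R$, as in \cite{D3}, reaches only $T(R) = \exp(c \log^2 R)$. We reach roughly $\exp(R^{0.54})$, for two reasons.

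First, we use a Morawetz estimate that pairs the mass of a fast wave with the energy density of the slower part of the solution. It is related to the bilinear identities of \cite{PV} and to the density-flux method of \cite{IT}. It requires only a small gap between the two speeds, so the induction can move in small additive steps.

Second, two waves of frequency $R/2$ generate frequency $R$ efficiently only when they are large in $L^{\infty}_x$. We show that they are exponentially small in $L^\infty_x$ outside a small set of times. To do so we prove the long time estimate on every set of times of suitable measure, however it is spread out. Here we separate the recent past from the distant past, as in \cite{Tao}. The endpoint $L^2_t L^{\infty}_x$ Strichartz estimate is false \cite{MS}, but it fails only by $\log T(R)$. This is a power of $R$ that we can afford.

Section two contains the linear estimates. Section three defines the weights and the sets of times. Section four proves the long time estimate, and section five deduces theorems \ref{acl} and \ref{main}. Two computations are postponed to the appendix. From now on $k \geq 4$.

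\section{Linear estimates}

The \emph{spectrum} of a function is the support of its Fourier transform in $x$. Implicit constants may depend on $k$. The parameter $\Lambda$ is large, and $A \lessapprox B$ means $A \leq (\log \Lambda)^C B$.

A pair $(q,r)$ is admissible if $\frac1q + \frac1r = \frac12$ and $q > 2$. We use the usual Strichartz estimates for admissible pairs, and the dispersive estimate $\| e^{it\Delta} f \|_{L^r} \lesssim |t|^{-(1 - 2/r)} \| f \|_{L^{r'}}$ for $r \geq 2$. See \cite{KV}.

\begin{lemma}\label{endpoint}
Let $K(t) = \min(\Lambda^2, |t|^{-1})$, and let $f$ have spectrum in $|\xi| \leq 2\Lambda$. Then $\| e^{it\Delta} f \|_{L^{\infty}} \lesssim K(t) \| f \|_{L^1}$. For every measurable $E \subset \R$,
\[
\sup_t \int_E K(t - t') dt' \lesssim \log(2 + \Lambda^2 |E|), \qquad \| e^{it\Delta} f \|_{L^2_t L^{\infty}_x(E \times \R^2)}^2 \lesssim \log(2 + \Lambda^2 |E|) \| f \|_{L^2}^2.
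\]
\end{lemma}

\emph{Proof:} The first bound combines the dispersive estimate with Bernstein's inequality. The second holds because $K$ is even and decreasing in $|t|$. The third follows from these by $TT^*$ and Schur's test. $\Box$

\begin{definition}[Frequency projections]
Let $\phi$ be smooth, radial and nonincreasing, with $\phi = 1$ on $|\xi| \leq 1$ and $\phi = 0$ on $|\xi| \geq 2$. Let $P_{\leq N}$ have symbol $\phi(\xi/N)$, and put $P_{>N} = 1 - P_{\leq N}$ and $P_N = P_{\leq N} - P_{\leq N/2}$.

Fix an even, nonnegative $\zeta \in C_0^{\infty}(-\frac12,\frac12)$ of integral one. For $R \geq 1$ let $\chi_R = 1_{[-R - 1/2, R + 1/2]} * \zeta$. Let $Q_{\leq R}$ have symbol $\chi_R(\xi_1)\chi_R(\xi_2)$, and put $Q_{>R} = 1 - Q_{\leq R}$.
\end{definition}

Write $|\xi|_{\infty} = \max(|\xi_1|, |\xi_2|)$. The symbol of $Q_{\leq R}$ equals one for $|\xi|_{\infty} \leq R$ and zero for $|\xi|_{\infty} \geq R+1$. Its derivatives are bounded uniformly in $R$.

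Call a weight $\omega$ \emph{tempered} if $\omega(x) \leq C \langle x - x' \rangle^C \omega(x')$. Sums, products and real powers of tempered weights are tempered. So is
\[
f^*(x) = \sup_{x'} \langle x - x' \rangle^{-4} |f(x')|.
\]
The kernel of $Q_{\leq R}$ has norm $O(\log^2(2+R))$ in $L^1(\langle x \rangle^4 dx)$. Therefore
\begin{equation}\label{maximal}
(Q_{\leq R} f)^* \lessapprox f^* \quad (1 \leq R \lesssim \Lambda), \qquad (P_{\leq N} f)^* \lesssim f^* \quad (N \geq 1).
\end{equation}

\begin{lemma}\label{mult}
If $\omega$ is tempered and $m$ is bounded together with all its derivatives, then $\| \omega\, m(D) f \|_{L^2} \lesssim \| \omega f \|_{L^2}$.
\end{lemma}

\emph{Proof:} Multiplication by $m$ is bounded on each Sobolev space $H^j$. Hence, for unit squares $S$ and $S'$, the operator $1_S m(D) 1_{S'}$ has norm $O_j(\langle \operatorname{dist}(S,S') \rangle^{-j})$ on $L^2$. Now apply Schur's test. $\Box$

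We will use (\ref{maximal}) and lemma \ref{mult} without comment.

\begin{definition}[Slab average]
Fix a real, even Schwartz function $\psi$ on $\R$ with spectrum in $[-\frac12,\frac12]$ and $\int \psi^2 = 1$. Let $\kappa = \psi^2 * \langle \cdot \rangle^{-2}$ and
\[
\A[f](x_1) = \int_{\R^2} \kappa(x_1 - x_1') f(x') dx'.
\]
\end{definition}

Then $\kappa \sim \kappa * \kappa \sim \langle \cdot \rangle^{-2}$, and $\kappa$ has spectrum in $[-1,1]$.

\begin{lemma}\label{slab}
Let $f$ have finite energy and spectrum in $|\xi| \leq 2\Lambda$. Put $f_0 = Q_{\leq 1} f$ and $f_1 = Q_{>1} f$. Then
\begin{align}
\sup_{x_2} (f_1^*)^2 + \int (f_1^*)^2 dx_2 &\lessapprox \A[|\nabla f|^2], \label{slab1} \\
\sup_{x_2} (f_0^*)^{k+2} + \int (f_0^*)^{2k+2} dx_2 &\lesssim \A[|\nabla f_0|^2 + |f_0|^{2k+2}]. \label{slab0}
\end{align}
\end{lemma}

\emph{Proof:} By Plancherel's theorem, $f_1$ is the convolution of $\nabla f$ with a kernel whose norm in $L^2(\langle x \rangle^8 dx)$ is $O(\sqrt{\log \Lambda})$. Thus $f_1^*(x)^2 \lessapprox \int \langle x - x' \rangle^{-8} |\nabla f(x')|^2 dx'$, which gives (\ref{slab1}). Next, $f_0$ is reproduced by a Schwartz kernel, so $f_0^*(x)^q \lesssim \int \langle x - x' \rangle^{-8} |f_0(x')|^q dx'$ for $q \geq 2$. Together with $\sup_{x_2} |f_0|^{k+2} \lesssim \int |f_0|^{k+1} |\partial_2 f_0| dx_2$, this gives (\ref{slab0}). $\Box$

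\begin{lemma}\label{garding}
Let $10 \leq \delta \leq R/10$ and $f \in H^1$. If $f$ has spectrum in $\xi_1 \geq R - 1$, then
\begin{equation}\label{fast}
\A[\im(\bar f \partial_1 f)] \geq (R-2) \A[|f|^2].
\end{equation}
If $f$ has spectrum in $\xi_1 \leq R - \delta + 1$, then
\begin{equation}\label{slow}
(R-2)\A[|f|^2] - \A[\im(\bar f \partial_1 f)] \gtrsim \delta \A[|f|^2] + R \A[|Q_{\leq R/4} f|^2].
\end{equation}
\end{lemma}

\emph{Proof:} Let $\psi_a(x) = \psi(x_1 - a)$. Since $\psi$ is real, the left side of (\ref{slow}) equals
\[
\int \langle x_1 - a \rangle^{-2} \int (R - 2 - \xi_1) |\widehat{\psi_a f}(\xi)|^2 d\xi \, da.
\]
Multiplication by $\psi_a$ moves the spectrum by at most $\frac12$, so (\ref{fast}) follows. In the second case the expression is
\[
\gtrsim \delta \A[|f|^2] + R \int \langle x_1 - a \rangle^{-2} \| f_a \|_{L^2}^2 da,
\]
where $f_a$ is the projection of $\psi_a f$ to $\xi_1 \leq R/2$. From $f = \int \psi_a^2 f \, da$ we get $Q_{\leq R/4} f = Q_{\leq R/4} \int \psi_a f_a \, da$. Hence
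\[
\A[|Q_{\leq R/4} f|^2] \lesssim \int \A[|\psi_a| |f_a|^2] da \lesssim \int \langle x_1 - a \rangle^{-2} \| f_a \|_{L^2}^2 da. \qquad \Box
\]

\section{Weights and sets adapted to the long time Strichartz estimate}

Fix a power of two $c \leq \frac{1}{10p}$. For a solution $u$, let
\[
v = P_{\leq \Lambda} u, \qquad g = u - v, \qquad u_l = P_{\leq c\Lambda} u, \qquad u_h = u - u_l, \qquad w_R = Q_{>R} v,
\]
and define the weights
\[
\wa(t,x) = v(t)^*(x), \qquad \wb = \wa^{k-1}.
\]
In sections three and four, $u$ is a solution on $I = [0,T_0]$, where $T_0 \leq e^{\sqrt{\Lambda}}$, and we assume
\begin{equation}\label{boot}
\begin{gathered}
\sup_{t \in I} \E_{\Lambda}(u(t)) \leq C_1, \qquad \| \wb u_h \|_{L^2_{t,x}(I \times \R^2)} \leq \Lambda^{-4/3}, \\
\| g \|_{L^p_t L^{2p}_x(I \times \R^2)} \leq C_1 \Lambda^{-3/p}, \qquad \| g \|_{L^{2k}_t L^{\infty}_x(I \times \R^2)} \leq C_1 \eta.
\end{gathered}
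\end{equation}
In these two sections constants may depend on $C_1$, and $\Lambda$ is large depending on $C_1$. Since $v$ is smooth in $x$ and $F(u) \in L^1_t L^2_x(I \times \R^2)$, the energy identities below are justified.

By (\ref{boot}), $\| w_R(t) \|_{L^2} \lesssim R^{-1}$ and $\| g(t) \|_{L^2} \lesssim \Lambda^{-1}$. Let $\gamma = \frac{k-1}{k+1} \geq \frac35$. Because $k \geq 4$, we have $2k - 2 \geq k+2$. So lemma \ref{slab} gives, at each time,
\begin{equation}\label{weights}
\| \wa \|_{L^{\infty}} + \| \wa \|_{L^{2k+2}} + \| \wb \|_{L^{2/\gamma}} + \int \sup_{x_2} \wb^2 \, dx_1 + \int \sup_{x_1} \wb^2 \, dx_2 \lessapprox 1.
\end{equation}

The function $v$ solves
\[
iv_t + \Delta v = G = F(v) + \C, \qquad G = P_{\leq \Lambda} F(u).
\]
Put $\mathcal S = 2\im(\nabla \bar v \cdot \nabla \C + \overline{F(v)} \C)$. Summing over $j$, direct calculation gives
\begin{align}
\partial_t |\nabla v|^2 + 2 \partial_j \im(\nabla \bar v \cdot \partial_j \nabla v) &= 2 \im(\nabla \bar v \cdot \nabla G), \label{kin} \\
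\partial_t \frac{|v|^{2k+2}}{k+1} + 2 \partial_j \im(\overline{F(v)} \partial_j v) &= \mathcal S - 2 \im(\nabla \bar v \cdot \nabla G). \label{pot}
\end{align}

\begin{lemma}\label{flux}
We have $\| \C(t) \|_{L^2} \lessapprox \| \wb u_h(t) \|_{L^2} + \| g(t) \|_{L^{2p}}^p$. If $\varphi(t,x)$ is real, $|\varphi| \leq 1$, and $\varphi$ has spectrum in $|\xi| \leq 1$, then
\[
\int_I \Big| \int \varphi \, \mathcal S \, dx \Big| dt \lessapprox \Lambda^{-2/3}.
\]
\end{lemma}

\emph{Proof:} See the appendix. $\Box$

Now fix
\[
\alpha = 0.54, \qquad R_0 = \Lambda^{1/20}, \qquad h(R) = (R/R_0)^{\alpha}, \qquad \delta(R) = \frac{R}{10 + 10h(R)},
\]
and
\begin{equation}\label{times}
T(R) = R^{-1} (R^2/R_0)^{200} e^{h(R)}, \qquad \tau(R) = R^{-1} e^{\gamma h(R)}.
\end{equation}

\begin{definition}[$R$-sets]
An $R$-interval is an interval of length at most $T(R)$. An $R$-small set is a measurable set of measure at most $\tau(R)$. An $R$-set is a set of either kind.
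\end{definition}

The following facts are immediate from the definitions.
\begin{enumerate}
\item[(a)] If $\frac{R}{2p} \leq R' \leq R$, then every $R$-set is a union of $O(e^{h(R) - h(R')})$ $R'$-sets.
\item[(b)] $\delta(R) \gtrsim R^{1-\alpha}$, and $h(R) - h(R - x) \leq \min(h(x), x/\delta(R))$ for $0 \leq x \leq R$.
\item[(c)] $T$ is increasing, and $\tau(\rho) \lesssim \tau(R)$ if $R_0 \leq \rho \leq R+1$.
\item[(d)] If $R \geq R_0$, then $T(R) \geq 1$ and $\tau(R) \leq \Lambda^{-6} T(R)^{\gamma}$.
\item[(e)] $\log(2 + \Lambda^2 T(R) + \Lambda^2 \tau(R)) \lessapprox R^{\alpha}$ for $1 \leq R \leq 2\Lambda$.
\end{enumerate}

For $\frac12 R_0^{1/2} \leq R \leq 2\Lambda$ let
\[
y_R = Q_{\leq R - \delta(R)} v, \qquad \wc_R = \wa^{k+1} + R^{-1/3} (Q_{>1} y_R)^*.
\]
The weight $\wc_R$ is tempered, and $\| \wc_R(t) \|_{L^2} \lessapprox 1$ by lemma \ref{slab}. Also $\wa^{2k} \leq \wb \wc_R$. We measure the solution and the nonlinearity by
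\begin{equation}
\B_R(t) = \| \wb \, w_R(t) \|_{L^2}, \qquad \N_R(t) = \| \wc_R^{-1} Q_{>R} F(v(t)) \|_{L^2}.
\end{equation}
The first is defined for all $R \geq 1$. At a time when $v(t) = 0$ we read $0/0$ as $0$. Since $Q_{>R} F(Q_{\leq R/2p} v) = 0$,
\begin{equation}\label{trivial}
\B_R(t) \lessapprox R^{-1}, \qquad \N_R(t) \lessapprox \B_{R/2p}(t) \lessapprox R^{-1}.
\end{equation}

\section{Long time Strichartz estimate}

\begin{theorem}[Long time Strichartz estimate]\label{lts}
Assume $(\ref{boot})$. For $1 \leq R \leq 2\Lambda$ and every $R$-set $E \subset I$,
\begin{equation}\label{ltsbound}
\| \B_R \|_{L^2(E)} \lessapprox R^{-3/2}.
\end{equation}
Moreover, proposition \ref{smoothing} below holds with $I' = I$.
\end{theorem}

\emph{Proof of theorem \ref{lts}:} Call an interval $I' \subset I$ \emph{good with constant $A$} if
\begin{equation}\label{good}
\| \N_R \|_{L^2(E)} \leq A R^{-4/3} \quad \text{for all } \tfrac12 R_0^{1/2} \leq R \leq 2\Lambda \text{ and all $R$-sets } E \subset I'.
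\end{equation}
By (\ref{trivial}), intervals of length at most $\Lambda^{-1}$ are good with constant $1$. If both halves of an interval are good with constant $1$, then the interval is good with constant $2$.

For the rest of this section, assume that $I'$ is good with constant $2$, and let $t_0$ be its left endpoint. Lemmas \ref{Bbound} and \ref{Nbound} below show that $\B_R$ and $\N_R$ then have $L^2$ norm $\lessapprox R^{-3/2}$ on $R$-sets in $I'$. The constants do not depend on $I'$. Since $R \gtrsim \Lambda^{1/40}$ in (\ref{good}), it follows that $I'$ is good with constant $1$. Repeatedly doubling the length shows that $I$ is good. So the theorem is reduced to these two lemmas. $\Box$

We have $|F(u) - F(v)| \lesssim \wa^{2k}|g| + |g|^p$ and $g = P_{>\Lambda} u_h$. By (\ref{boot}) and (\ref{good}), we may therefore write
\begin{equation}\label{weq}
(i\partial_t + \Delta) w_R = Q_{>R} G = G_R + Q_{>R} e, \qquad \| e \|_{L^1_t L^2_x(I \times \R^2)} \lesssim \Lambda^{-3},
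\end{equation}
where, for every $R$-set $E \subset I'$,
\begin{equation}\label{GR}
\| \wc_R^{-1} G_R \|_{L^2_{t,x}(E \times \R^2)} \lesssim R^{-4/3}, \qquad \| G_R \|_{L^2_t L^1_x(E \times \R^2)} \lessapprox R^{-4/3}.
\end{equation}
Here $G_R$ and $e$ have spectrum in $|\xi| \leq 2\Lambda$, and $G_R$ also has spectrum in $|\xi|_{\infty} \geq R$. The bounds (\ref{GR}) hold for $Q_{>R}F(v)$ as well.

Suppose $R \geq R_0$ and $t \in I'$. Cutting the past into intervals of length $T = T(R)$ gives
\begin{equation}\label{farpast}
\int_{t_0 \leq t' \leq t - T} K(t - t') \| G_R(t') \|_{L^1} dt' \lessapprox \sum_{1 \leq j \leq |I|} \frac{T^{1/2}}{jT} \lesssim \Lambda^{1/2} T^{-1/2}.
\end{equation}

\begin{lemma}[Focusing is rare]\label{rare}
We have
\begin{equation}\label{sup}
\| w_R \|_{L^2_t L^{\infty}_x(E \times \R^2)} \lessapprox R^{\alpha/2 - 1}
\end{equation}
if $E \subset I'$ is an $R$-interval and $\frac12 R_0^{1/2} \leq R \leq 2\Lambda$, or if $E \subset I'$ is $R$-small and $R_0 \leq R \leq 2\Lambda$. In the latter range the set
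\begin{equation}\label{XR}
X_R = \big\{ t \in I' : \| w_R(t) \|_{L^{\infty}} > R^{-1/5} e^{-\gamma h(R)/2} \big\}
\end{equation}
is $R$-small.
\end{lemma}

\emph{Proof:} For an interval, use Duhamel's formula from its left endpoint. By lemma \ref{endpoint} and (e), the free term and the term containing $e$ contribute $\lessapprox R^{\alpha/2} R^{-1}$. By Young's inequality, $G_R$ contributes $\lessapprox R^{\alpha} R^{-4/3} \leq R^{\alpha/2 - 1}$.

For an $R$-small set, start from $t_0$. The free term and the term containing $e$ are bounded as before. The times $t'$ with $|t - t'| \leq T(R)$ again contribute $\lessapprox R^{\alpha - 4/3}$. This follows from Minkowski's inequality, because every translate of $E$ is $R$-small. By (\ref{farpast}) and (d), earlier times contribute $\lessapprox (\tau(R) \Lambda / T(R))^{1/2} \leq \Lambda^{-5/2}$.

If $X_R$ had a subset of measure $\tau(R)$, then (\ref{sup}) would give $R^{-0.7} \lessapprox R^{-0.73}$. This is false for large $\Lambda$. $\Box$

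The next estimate expresses the fact that a wave of frequency above $R$ overtakes each portion of the slower energy only once. Let
\[
\W_R(t,x_1) = \sup_{x_2} \wb^2 + \int \wc_R^2 \, dx_2, \qquad \omega_R = \wb + \wc_R.
\]
Since $\wc_R$ is tempered, $\omega_R^2 \lesssim \W_R$.

\begin{proposition}[Bilinear estimate]\label{smoothing}
Let $R_0^{1/2} \leq R \leq 2\Lambda$. Let $J \subset I'$ be an interval of length at most $2T(R)$, and let $t_1 \in J$. Suppose that $z \in C(J; L^2)$ solves $iz_t + \Delta z = f \in L^1_t L^2_x$. If $z$ has spectrum in $\xi_1 \geq R - 1$, then
\begin{equation}\label{mor}
R \int_J \int \W_R |z|^2 dx dt \lessapprox \| z \|_{L^{\infty}_t L^2_x}^2 + \int_J \int |z| |f| dx dt.
\end{equation}
If instead $f = f_1 + f_2$, and $z, f_1, f_2$ have spectrum in $|\xi|_{\infty} \geq R$, then on $J \times \R^2$,
\begin{equation}\label{smooth}
\| \omega_R z \|_{L^2_{t,x}} \lessapprox R^{-1/2} \big( \| z(t_1) \|_{L^2} + \| f_2 \|_{L^1_t L^2_x} \big) + R^{-1} \| \omega_R^{-1} f_1 \|_{L^2_{t,x}}.
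\end{equation}
\end{proposition}

\emph{Proof:} Write $\delta = \delta(R)$, $y = y_R$ and $w = v - y = w_{R - \delta}$. Define
\[
\mathfrak m = |\nabla y|^2 + \frac{|v|^{2k+2}}{k+1}, \qquad q_j = 2\im\big(\nabla \bar y \cdot \partial_j \nabla y + \overline{F(v)} \partial_j y\big).
\]
By (\ref{pot}) and the analogue of (\ref{kin}) for $y$, we have $\partial_t \mathfrak m + \partial_j q_j = \mathcal S'$, where
\[
\mathcal S' = \mathcal S - 2\partial_j \im(\overline{F(v)} \partial_j w) - 2\im(\nabla \bar w \cdot \nabla G) - 2 \im(\nabla \bar y \cdot \nabla Q_{> R - \delta} G).
\]
We claim that, for $\varphi$ as in lemma \ref{flux},
\begin{equation}\label{source}
\int_J \Big| \int \varphi \, \mathcal S' dx \Big| dt \lessapprox 1.
\end{equation}
Lemma \ref{flux} covers $\mathcal S$. In the other three terms, the frequencies of the two factors differ by at most one. So we may replace $v$ in $w$ and $y$ by
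\[
w_{R - \delta - 2} = \sum_N Q_{\leq 2N} w_N,
\]
where $N = 2^j (R - \delta - 2) \leq 2\Lambda$ and $j \geq 0$. In the $N$-th term we may also replace $F(v)$ and $G$ by $Q_{>N-2} F(v)$ and $Q_{>N-2} G$.

By (a)--(c), $J$ is a union of $O(1)$ $(N-2)$-intervals. Move the derivatives onto $\varphi$ and $Q_{\leq 2N} w_N$. Then (\ref{weq}), (\ref{GR}) and (\ref{sup}) bound the $N$-th term, up to logarithms, by
\[
N^2 N^{\alpha/2 - 1} N^{-4/3} + N^2 N^{-1} \Lambda^{-3} \lesssim 1.
\]
There are $O(\log \Lambda)$ terms, so (\ref{source}) holds.

To prove (\ref{mor}) we may assume, by approximation, that $z$ has bounded spectrum. Let $\Phi$ be a bounded primitive of $\kappa * \kappa$, and set
\[
M(t) = \int \int \Phi(x_1 - x_1') |z(t,x)|^2 \mathfrak m(t,x') dx dx'.
\]
Then $|M(t)| \lesssim \| z(t) \|_{L^2}^2$, and
\begin{align*}
M'(t) &= \int \Big( \A[2\im(\bar z \partial_1 z)] \A[\mathfrak m] - \A[|z|^2] \A[q_1] \Big) dx_1 \\
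&\quad + \int \int \Phi(x_1 - x_1') \Big( |z(x)|^2 \mathcal S'(x') + 2\im(\bar z f)(x) \mathfrak m(x') \Big) dx dx'.
\end{align*}
Since $\Phi$ has spectrum in $[-1,1]$, (\ref{source}) bounds the time integral of the second line by the right side of (\ref{mor}).

For the first line, apply (\ref{fast}) to $z$ and (\ref{slow}) to $\nabla y$. The term $|F(v)| |\partial_1 y| \lessapprox \mathfrak m$ can be absorbed, because $\delta$ exceeds a positive power of $\Lambda$. The integrand is therefore $\gtrsim \A[|z|^2] \A[D]$, where
\[
D = \delta |\nabla y|^2 + R |\nabla Q_{\leq R/4} v|^2 + R |v|^{2k+2}.
\]
As $\kappa * \kappa \sim \kappa$, this proves (\ref{mor}) with $\A[D]$ in place of $R\W_R$. It remains to show that
\begin{equation}\label{Wbound}
\W_R \lessapprox R^{-1} \A[D] + \mu(t), \qquad \text{with } \int_J \mu(t) dt \lessapprox R^{-1}.
\end{equation}

By (\ref{slab1}), the second summand of $\wc_R$ contributes $\lessapprox R^{-2/3} \A[|\nabla y|^2]$. This is acceptable, since $R^{-2/3} \lesssim \delta/R$. To treat the powers of $\wa$, split
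\[
v = Q_{\leq R/4} v + Q_{>R/4} y + w.
\]
The first piece contributes $\lessapprox R^{-1}\A[D]$ by lemma \ref{slab}. If $v'$ is either of the other two pieces, then (\ref{slab1}) gives
\[
\sup_{x_2} (v'^*)^{2k-2} + \int (v'^*)^{2k+2} dx_2 \lessapprox \| v' \|_{L^{\infty}}^4 \A[|\nabla v'|^2] \lessapprox \| v' \|_{L^{\infty}}^2.
\]
For $v' = w$, lemma \ref{rare} shows that the right side has time integral $\lessapprox R^{\alpha - 2}$. We include it in $\mu$.

Now let $v' = Q_{>R/4} y = Q_{\leq R - \delta} w_{R/4}$. If $R < 4R_0$, then $\delta \sim R$ and the middle expression is $\lessapprox R^{-1}\A[D]$. Suppose $R \geq 4R_0$. For $t \notin X_{R/4}$, the middle expression is $\lessapprox R^{-4/5} \A[|\nabla y|^2]$, which is acceptable. On $X_{R/4}$ the right side has time integral $\lessapprox R^{\alpha - 2}$, by lemma \ref{rare}. This proves (\ref{Wbound}), and hence (\ref{mor}).

The same argument applies to the three other half planes $\pm \xi_j \geq R - 1$, with the coordinates exchanged when $j=2$. To prove (\ref{smooth}), use multipliers as in lemma \ref{mult} to split the equation into four pieces, one in each half plane. For each piece, combine (\ref{mor}) with
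\[
\| z \|_{L^{\infty}_t L^2_x}^2 \leq \| z(t_1) \|_{L^2}^2 + 2 \int_J \int |z||f| dx dt
\]
and the Cauchy--Schwarz inequality. $\Box$

Dispersion in the transverse direction turns this into an estimate at a fixed time.

\begin{lemma}\label{fixedtime}
Let $R$, $J$ and $t_1$ be as in proposition \ref{smoothing}. Suppose $f$ has spectrum in $\{ |\xi|_{\infty} \geq R, \ |\xi| \leq 2\Lambda \}$. Then for $t \in J$,
\[
\Big\| \wb(t) \int_{t_1}^t e^{i(t - t')\Delta} f(t') dt' \Big\|_{L^2_x} \lessapprox R^{(\alpha - 1)/2} \| \wc_R^{-1} f \|_{L^{\infty}_t L^2_x(J \times \R^2)}.
\]
\end{lemma}

\emph{Proof:} As above, we may assume that $f$ has spectrum in $\xi_1 \geq R - 1$. Let $\| \varphi_0 \|_{L^2} = 1$ and $\varphi = \wb(t) \varphi_0$. By (\ref{weights}), $\| \varphi \|_{L^1_{x_2} L^2_{x_1}} \lessapprox 1$.

Let $\Pi$ have symbol $1_{\xi_1 \geq R - 1} \, \phi(0, \xi_2 / 2\Lambda)$, and put $Z(t') = e^{i(t' - t)\Delta} \Pi \varphi$. By duality it suffices to bound $\| \wc_R Z \|_{L^1_t L^2_x(J \times \R^2)}$. The one dimensional dispersive estimate in $x_2$ gives
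\[
|Z(t',x)| \lesssim K(t' - t)^{1/2} \int |z_a(t',x_1)| da, \qquad z_a(t') = e^{i(t' - t)\partial_1^2} 1_{D_1 \geq R - 1} \varphi(\cdot, a).
\]
Apply (\ref{mor}) to the product of $z_a$ with a normalized free wave in $x_2$. This gives
\[
\| \W_R^{1/2} z_a \|_{L^2(J \times \R)} \lessapprox R^{-1/2} \| \varphi(\cdot,a) \|_{L^2}.
\]
By the inequalities of Minkowski and Cauchy--Schwarz, and by (e),
\[
\| \wc_R Z \|_{L^1_t L^2_x} \lesssim \Big( \int_J K(t' - t) dt' \Big)^{1/2} \int \| \W_R^{1/2} z_a \|_{L^2(J \times \R)} da \lessapprox R^{\alpha/2} R^{-1/2}. \qquad \Box
\]

\begin{lemma}\label{Bbound}
The bound $(\ref{ltsbound})$ holds for $1 \leq R \leq 2\Lambda$ and every $R$-set $E \subset I'$.
\end{lemma}

\emph{Proof:} If $|E| \lesssim R^{-1}$, use (\ref{trivial}). This covers $R$-intervals with $R \leq R_0^{1/2}$ and $R$-small sets with $R \leq R_0$. For the remaining intervals, apply (\ref{smooth}) to (\ref{weq}).

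So let $R \geq R_0$ and let $E$ be $R$-small. Write $T = T(R)$ and $\tau = \tau(R)$. Divide $I'$ into consecutive intervals $J_0, J_1, \dots$ of length $T$, the last possibly shorter. Let $t_j$ be the left endpoint of $J_j$, and put $t_{-1} = t_0$ and $J_{-1} = \emptyset$. For $t \in J_j$,
\[
w_R(t) = w^{(1)}(t) - i \int_{t_0}^{t_{j-1}} e^{i(t - t')\Delta} G_R dt' - i \int_{t_{j-1}}^t e^{i(t - t')\Delta} G_R dt' =: w^{(1)} + w^{(2)} + w^{(3)},
\]
where $w^{(1)}$ has initial value $w_R(t_0)$ and forcing term $Q_{>R} e$.

\emph{The first term.} By Minkowski's inequality, it is enough to prove
\begin{equation}\label{freesparse}
\| \wb \, e^{it\Delta} Q_{>R} \varphi \|_{L^2_{t,x}(E \times \R^2)} \lessapprox R^{-1/2} \| \varphi \|_{L^2}.
\end{equation}
Use $TT^*$. The blocks $J_j \times J_{j'}$ with $|j - j'| \leq 1$ together have norm $\lessapprox R^{-1}$, by (\ref{smooth}). On the other blocks $|t - t'| \geq T$. There lemma \ref{mult}, the dispersive estimate and $\| \wb \|_{L^{2/\gamma}} \lessapprox 1$ give
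\[
\| \wb(t) Q_{>R}^2 e^{i(t - t')\Delta} \wb(t') \|_{L^2 \to L^2} \lessapprox T^{-\gamma}.
\]
So these blocks together have norm $\lessapprox |E| T^{-\gamma} \leq \Lambda^{-6}$. This proves (\ref{freesparse}).

\emph{The second term.} By (\ref{farpast}), $\| w^{(2)}(t) \|_{L^{\infty}} \lessapprox (\Lambda/T)^{1/2}$. Also
\[
\| w^{(2)}(t) \|_{L^2} = \| w_R(t_{j-1}) - w^{(1)}(t_{j-1}) \|_{L^2} \lesssim 1.
\]
H{\"o}lder's inequality gives $\| \wb w^{(2)}(t) \|_{L^2} \lessapprox (\Lambda/T)^{\gamma/2}$. By (d), its norm in $L^2(E)$ is $\lessapprox \Lambda^{-5/2}$.

\emph{The third term.} Let $Y \subset I'$ be the set where $\| \wc_R^{-1} G_R(t) \|_{L^2} > C R^{-4/3} \tau^{-1/2}$. If $C$ is large, then (\ref{GR}) forces $Y$ to be $R$-small.

For $1_Y G_R$, apply (\ref{smooth}) on each $J_{j-1} \cup J_j$ and sum the squares. By (\ref{GR}) on $Y$, the contribution is $\lessapprox R^{-7/3}$. For $1_{I' \setminus Y} G_R$, lemma \ref{fixedtime} gives a contribution
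\[
\lessapprox |E|^{1/2} R^{(\alpha - 1)/2} R^{-4/3} \tau^{-1/2} \leq R^{-3/2}. \qquad \Box
\]

For the nonlinear estimate we need a quantitative form of the subadditivity of $h$.

\begin{lemma}\label{numerical}
If $r \geq \rho_1 \geq \dots \geq \rho_{2k} \geq 0$, then
\[
h\Big(r + \sum_{i=1}^{2k} \rho_i\Big) - h(r) \leq 0.46 \sum_{i=1}^{k+1} h(\rho_i).
\]
\end{lemma}

\emph{Proof:} See the appendix. $\Box$

\begin{lemma}\label{Nbound}
For $\frac12 R_0^{1/2} \leq R \leq 2\Lambda$ and every $R$-set $E \subset I'$, we have $\| \N_R \|_{L^2(E)} \lessapprox R^{-3/2}$.
\end{lemma}

\emph{Proof:} Let $\delta = \delta(R)$, $y = y_R$ and $\rho_* = \max(R_0, \delta)$. If $\rho_* \geq \frac{R}{100k}$, then $h(R) \lesssim 1$. In that case the claim follows from (\ref{trivial}), (a) and lemma \ref{Bbound}. So assume $\rho_* < \frac{R}{100k}$.

We have $\| \wc_R^{-1}(F(v) - F(y)) \|_{L^2} \lessapprox \B_{R - \delta}$. This is acceptable by (a), (b) and lemma \ref{Bbound}. To estimate $Q_{>R} F(y)$, write $y$ as the sum of the $O(\log \Lambda)$ pieces
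\[
y^{0} = Q_{\leq \rho_*} y, \qquad y^{\rho} = (Q_{\leq 1.01\rho} - Q_{\leq \rho}) y, \qquad \rho = 1.01^j \rho_* \leq R, \quad j \geq 0.
\]
The piece $y^0$ has spectrum in $|\xi|_{\infty} \leq 2\rho_*$. For $\rho > 0$, $y^{\rho}$ has spectrum in $\rho \leq |\xi|_{\infty} \leq 1.02\rho$.

It suffices to treat one term $Q_{>R}(y^{r} y^{\rho_1} \cdots y^{\rho_{2k}})$ with $r \geq \rho_1 \geq \dots \geq \rho_{2k}$. Complex conjugates play no role and are omitted. The term vanishes unless $r \geq R/(1.02p)$. Let
\[
R' = \max\Big(r, \ R - 1.02 \sum_i \rho_i - 4k\rho_*\Big) - 1,
\]
so that $\frac{R}{2p} \leq R' \leq R$. Considering spectra, we may replace $y^r$ by $Q_{>R'} y^r$. This factor satisfies $\| \wb Q_{>R'} y^r \|_{L^2} \lesssim \B_{R'}$.

By (b), $h(R) \leq h(R' + 1.02 \sum \rho_i) + O(1)$. Since $0.999\rho_1 \leq R'$, lemma \ref{numerical} applies to $R'$ and the numbers $0.999 \rho_i$. Using also the concavity of $h$, we get
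\begin{equation}\label{gain}
h(R) - h(R') \leq 1.03 \cdot 0.46 \sum_{i=1}^{k+1} h(\rho_i) + O(1) \leq \nu \sum_{i=1}^{k+1} h(\rho_i) + O(1),
\end{equation}
where $\nu = \frac{\gamma k}{k+1} \geq 0.48$.

Let $X$ be the union of the sets $X_{\rho_i}$ with $\rho_i > 0$. By lemma \ref{rare} and (c), $X$ is a union of $O(1)$ $R'$-small sets. On $X$ we use only $|y^{\rho_i}| \lessapprox \wa$. The contribution is $\lessapprox \| \B_{R'} \|_{L^2(X)} \lessapprox R^{-3/2}$.

Now let $t \notin X$ and $\rho = \rho_i > 0$. We have both $|y^{\rho}| \lessapprox \| w_{\rho}(t) \|_{L^{\infty}}$ and $|y^{\rho}| \lessapprox (Q_{>1} y)^*$. Take the geometric mean with exponents $\frac{k}{k+1}$ and $\frac{1}{k+1}$. Since $\rho^{-k/5} \leq \delta^{-4/5} \lesssim R^{-1/3}$, (\ref{XR}) gives
\[
|y^{\rho}| \lessapprox e^{-\nu h(\rho)/2} \big( \rho^{-k/5} (Q_{>1} y)^* \big)^{\frac{1}{k+1}} \lesssim e^{-\nu h(\rho)/2} \, \wc_R^{\frac{1}{k+1}}.
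\]
The resulting bound also holds for $\rho = 0$, because $\wa^{k+1} \leq \wc_R$. Use it for $i \leq k+1$, and bound each of the other $k-1$ factors by $\wa$. By (\ref{gain}),
\[
|y^{\rho_1} \cdots y^{\rho_{2k}}| \lessapprox e^{-(h(R) - h(R'))/2} \, \wc_R \wb.
\]
So $E \setminus X$ contributes $\lessapprox e^{-(h(R) - h(R'))/2} \| \B_{R'} \|_{L^2(E)}$. This is $\lessapprox R^{-3/2}$ by (a) and lemma \ref{Bbound}. $\Box$

\section{Global well-posedness and scattering}

By time reversal it suffices to consider $t \geq 0$.

\emph{Proof of theorem \ref{acl}:} We show that, for suitable $C_1$, $\eta$ and $\Lambda_0$, the bounds (\ref{boot}) improve by a factor of two. In this proof the constants in $\lesssim$ are independent of $C_1$. Those in $\lessapprox$ may depend on it.

Let $R_* = c\Lambda/4$. Then $h(R_*) \sim \Lambda^{0.513}$, so $I$ is an $R_*$-interval. By theorem \ref{lts},
\begin{equation}\label{vhigh}
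\| \wb P_{>c\Lambda} v \|_{L^2_{t,x}(I \times \R^2)} \lesssim \| \B_{R_*} \|_{L^2(I)} \lessapprox \Lambda^{-3/2},
\end{equation}
and (\ref{smooth}) holds on $I$ with $R = R_*$. The dual of its homogeneous case, the Strichartz estimates and the Christ--Kiselev lemma \cite{CK} show that, for $N \geq 2\Lambda$,
\begin{equation}\label{CKbound}
\Big\| \int_0^t e^{i(t - t')\Delta} P_N(\wb f) dt' \Big\|_{L^{\infty}_t L^2_x \cap L^4_{t,x}} \lessapprox \Lambda^{-1/2} \| f \|_{L^2_{t,x}}.
\end{equation}

Let $N$ range over $2\Lambda, 4\Lambda, \dots$, so that $g = \sum_N P_N u$. For $\beta \in \{\sigma, s\}$ put
\[
U_{\beta}^2 = \sum_N N^{2\beta} \| P_N u \|_{L^{\infty}_t L^2_x \cap L^4_{t,x}}^2, \qquad V_{\beta}^2 = \sum_N N^{2\beta} \| \wb P_N u \|_{L^2_{t,x}}^2,
\]
with norms over $I \times \R^2$. Both are finite by theorem \ref{local}. We have $P_N F(P_{\leq cN} u) = 0$ and
\[
|F(u) - F(P_{\leq cN} u)| \lesssim \big( \wa^{2k} + \| g(t) \|_{L^{\infty}}^{2k} \big) |P_{>cN} u|, \qquad \wa^{2k} \lessapprox \wb^2.
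\]
Write $P_{>cN} u = P_{>cN} v + P_{>cN} g$. The first summand is nonzero for only $O(1)$ values of $N$, and it obeys the bound (\ref{vhigh}). The second is summed by the discrete Hardy inequality. So (\ref{CKbound}), (\ref{smooth}) and (\ref{boot}) give
\[
U_{\beta} \lesssim Z_{\beta}, \qquad V_{\beta} \lessapprox \Lambda^{-1/2} Z_{\beta},
\]
where
\[
Z_{\beta} = \| g(0) \|_{\dot H^{\beta}} + \Lambda^{-1/3} (V_{\beta} + \Lambda^{\beta - 3/2}) + (C_1 \eta)^{2k} (U_{\beta} + C_1 \Lambda^{\beta - 1}).
\]
If $\eta$ is small in terms of $C_1$ and $\Lambda$ is large, it follows that $Z_{\beta} \leq 2 (\| g(0) \|_{\dot H^{\beta}} + \Lambda^{\beta - 1})$. Hence
\begin{equation}\label{tail}
U_{\sigma} \lesssim \Lambda^{\sigma - 1}, \qquad U_s \lesssim \eta, \qquad \| \wb g \|_{L^2_{t,x}} \lesssim \Lambda^{-\sigma} V_{\sigma} \lessapprox \Lambda^{-3/2}.
\end{equation}

By (\ref{vhigh}) and (\ref{tail}), $\| \wb u_h \|_{L^2_{t,x}} \lessapprox \Lambda^{-3/2}$. The inequalities of Bernstein and Littlewood--Paley give $\| g \|_{L^p_t L^{2p}_x} \lesssim U_{\sigma} \lesssim \Lambda^{-3/p}$. For $q \geq 4$, Bernstein's inequality also gives $\| P_N u \|_{L^q_t L^{\infty}_x} \lesssim N^{1 - 2/q} \| P_N u \|_{L^{\infty}_t L^2_x \cap L^4_{t,x}}$. So by Schur's test,
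\[
\| g \|_{L^{2k}_t L^{\infty}_x}^2 \leq 2 \sum_{N \leq N'} \| P_N u \|_{L^{\infty}_{t,x}} \| P_{N'} u \|_{L^k_t L^{\infty}_x} \lesssim U_s^2 \lesssim \eta^2.
\]
Finally, add (\ref{kin}) and (\ref{pot}), and apply lemma \ref{flux} with $\varphi = 1$. This gives $|E(v(t)) - E(v(0))| \lessapprox \Lambda^{-2/3}$. Therefore $\E_{\Lambda}(u(t)) \lesssim 1$.

Choose $C_1$ large, then $\eta$ small, then $\Lambda_0$ large. By continuity, (\ref{boot}) and (\ref{tail}) hold on every interval $[0,T_0] \subset [0,e^{\sqrt{\Lambda}}]$ on which $u$ exists. They bound $v$ in $L^{\infty}_t L^{4k}_x$. Since $\dot H^s \subset L^{2k}$, they also give
\[
\| g \|_{L^{4k}_{t,x}}^2 \leq \| g \|_{L^{2k}_t L^{\infty}_x} \| g \|_{L^{\infty}_t L^{2k}_x} \lesssim \eta^2.
\]
By theorem \ref{local}, $u$ exists on all of $[0,e^{\sqrt{\Lambda}}]$, and (\ref{boot}) holds there. $\Box$

\emph{Proof of theorem \ref{main}, global existence:} For dyadic $N \geq 2$ let $c_N = N^{-2/k} \E_N(u_0)$. We use the inequality $\sigma < s < 1$, the embedding $\dot H^s \subset L^{2k}$, and the Gagliardo--Nirenberg inequality $\| f \|_{L^{2k+2}}^{2k+2} \lesssim \| f \|_{L^{2k}}^{2k} \| \nabla f \|_{L^2}^2$. They give
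\[
\sum_N c_N \lesssim \| u_0 \|_{\dot H^s}^2 + \| u_0 \|_{\dot H^s}^{2k+2} < \infty.
\]
The sum of $1/\log N$ over dyadic $N$ diverges. So there are arbitrarily large $N$ with $c_N \leq (20 \log N)^{-1}$. For such $N$ set
\begin{equation}\label{choice}
\Lambda = (20 \log N)^2, \qquad \lambda = \Lambda/N, \qquad T_0 = e^{\sqrt{\Lambda}} = N^{20}.
\end{equation}
Since $k \geq 4$, the rescaled solution (\ref{scaling}) satisfies
\[
\E_{\Lambda}(u^{\lambda}(0)) = \lambda^{2/k} \E_N(u_0) = \Lambda^{2/k} c_N \leq 1.
\]
Also $\| P_{>\Lambda} u^{\lambda}(0) \|_{\dot H^s} = \| P_{>N} u_0 \|_{\dot H^s} \leq \eta$ when $N$ is large. By theorem \ref{acl}, $u^{\lambda}$ exists on $[0,T_0]$. So $u$ exists up to time $\lambda^2 T_0 \geq N^{18}$. Letting $N \to \infty$ shows that $u$ is global. $\Box$

To prove scattering we use the following known estimate.

\begin{theorem}[Interaction Morawetz estimate]\label{imor}
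Suppose $v \in C(I; H^1(\R^2))$ has bounded spectrum and solves $iv_t + \Delta v = F(v) + \C$. Then
\[
\| v \|_{L^4_t L^8_x}^4 \lesssim \| |\nabla|^{1/2} |v|^2 \|_{L^2_{t,x}}^2 \lesssim \| v \|_{L^{\infty}_t H^1_x}^4 + \| v \|_{L^{\infty}_t H^1_x}^3 \| \C \|_{L^1_t H^1_x}.
\]
\end{theorem}

\emph{Proof:} The estimate of \cite{CGT} and \cite{PV} is obtained by differentiating
\[
\int \int |v(x')|^2 \frac{x - x'}{|x - x'|} \cdot \im(\bar v \nabla v)(x) dx dx'.
\]
The forcing term adds $O(\| v \|_{H^1}^3 \| \C \|_{H^1})$ to the derivative. $\Box$

\emph{Proof of theorem \ref{main}, scattering:} Let $u_0 \in H^s$. Constants may now depend on $\| u_0 \|_{L^2}$. Put
\[
r = 2k+2, \qquad q = 2k(k+1), \qquad \theta = 1 - \frac2r = \frac{k}{k+1}.
\]
The space $L^q_t L^r_x$ is invariant under (\ref{scaling}). It contains $e^{it\Delta} u_0$, by the Strichartz and Sobolev inequalities. Moreover,
\begin{equation}\label{disp}
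\| e^{i(t - t')\Delta} F(u(t')) \|_{L^r} \lesssim |t - t'|^{-\theta} \| u(t') \|_{L^r}^p.
\end{equation}
As in \cite{Kato}, the Hardy--Littlewood--Sobolev inequality gives, on any interval $[t_1,t_2]$,
\[
\| u \|_{L^q_t L^r_x} \leq \| e^{i(t - t_1)\Delta} u(t_1) \|_{L^q_t L^r_x} + C \| u \|_{L^q_t L^r_x}^p.
\]
So there is $\varepsilon_0(k) > 0$ such that $u \in L^q_t L^r_x([0,\infty) \times \R^2)$ provided that, for some $t_1 \geq 0$,
\begin{equation}\label{criterion}
\| e^{i(t - t_1)\Delta} u(t_1) \|_{L^q_t L^r_x([t_1,\infty) \times \R^2)} \leq \varepsilon_0.
\end{equation}

Take $N$, $\Lambda$, $\lambda$, $T_0$ as in (\ref{choice}). Form $v$, $g$ and $\C$ from $u^{\lambda}$, so that (\ref{boot}) holds on $[0,T_0]$. Conservation of mass gives $\| v(t) \|_{H^1} \lesssim \lambda^{-s} \leq N$. Since $\C$ has spectrum in $|\xi| \lesssim \Lambda$, lemma \ref{flux} gives $\| \C \|_{L^1_t H^1_x} \lesssim T_0^{1/2}$.

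Next, $r \geq 8$ and (\ref{weights}) imply $\| v \|_{L^r}^p \lesssim \| v \|_{L^r}^{r/2} \lessapprox \| v \|_{L^8}^4$. Also
\[
\| g \|_{L^r_{t,x}}^r \leq \| g \|_{L^{\infty}_t L^2_x} \| g \|_{L^p_t L^{2p}_x}^p \lesssim 1.
\]
By theorem \ref{imor} and H{\"o}lder's inequality in time,
\begin{equation}\label{average}
\int_0^{T_0} \| u^{\lambda}(t) \|_{L^r}^p dt \lessapprox N^4 T_0^{1/2}.
\end{equation}

By (\ref{disp}) and Minkowski's inequality, the left side of (\ref{criterion}) for $u^{\lambda}$ is at most
\[
\| e^{it\Delta} u_0 \|_{L^q_t L^r_x([\lambda^2 t_1,\infty) \times \R^2)} + C \int_0^{t_1} (t_1 - t')^{\frac1q - \theta} \| u^{\lambda}(t') \|_{L^r}^p dt'.
\]
For $t_1 \in [T_0/2, T_0]$, the first term tends to zero as $N \to \infty$. Since $\frac34 \leq \theta - \frac1q < 1$, (\ref{average}) shows that the second term has average $\lessapprox N^4 T_0^{-1/4} = N^{-1}$ over these $t_1$. So for large $N$, (\ref{criterion}) holds for $u^{\lambda}$ at some time. By scaling it holds for $u$.

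Finally, let $(\tilde q, r)$ be admissible. For $\beta = 0$ and $\beta = s$, the fractional product rule gives
\[
\| |\nabla|^{\beta} F(u) \|_{L^{\tilde q'}_t L^{r'}_x} \lesssim \| u \|_{L^q_t L^r_x}^{2k} \| |\nabla|^{\beta} u \|_{L^{\tilde q}_t L^r_x}.
\]
Divide $[0,\infty)$ into finitely many intervals on which $\| u \|_{L^q_t L^r_x}$ is small. It follows that all admissible Strichartz norms of $u$ and $|\nabla|^s u$ are finite on $[0,\infty)$. Hence $u \in L^{4k}_{t,x}$, and $e^{-it\Delta} u(t)$ is Cauchy in $H^s$ as $t \to \infty$. $\Box$

\section{Appendix}

Here we prove the two lemmas that were postponed.

\emph{Proof of lemma \ref{flux}:} Write $P = P_{\leq \Lambda}$, so that $v = u_l + Pu_h$. The function $F(u_l)$ and the coefficients of the real linear map $F'(u_l)$ have spectrum in $|\xi| \leq \Lambda/5$. In particular,
\[
\C = P\big(F(u) - F(u_l)\big) - \big(F(v) - F(u_l)\big).
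\]
We have $|u_l| + |Pu_h| \lesssim \wa$ and $|u_h| \lesssim \wa + |g|$. Distinguishing $|g| \leq \wa$ from $|g| > \wa$ gives
\begin{align*}
|F(u) - F(u_l)| &\lesssim \wa^{2k} |u_h| + |g|^p, \\
|F(u) - F(u_l) - F'(u_l) u_h| &\lesssim \wa^{2k-1} |u_h|^2 + |g|^p.
\end{align*}
The same bounds hold with $v$ and $Pu_h$ in place of $u$ and $u_h$. Since $\wa^{2k} \lessapprox \wb^2$, we can write $\C = \C' + \C''$ with
\begin{equation}\label{Csplit}
\| \wb^{-1} \C' \|_{L^2} \lessapprox \| \wb u_h \|_{L^2}, \qquad \| \C'' \|_{L^2} \lesssim \| g \|_{L^{2p}}^p.
\end{equation}
This proves the first assertion.

Let $H(f) = -\nabla \cdot (\varphi \nabla f) + \varphi F(f)$. Integrating by parts,
\[
\int \varphi \, \mathcal S \, dx = 2 \im \int \overline{H(v)} \, \C \, dx.
\]
By Bernstein's inequality $|\nabla \varphi| \lesssim 1$. Therefore
\[
\| H(v) \|_{L^2} + \| H(u_l) \|_{L^2} \lessapprox \Lambda, \qquad |H(u_l)| \lessapprox \Lambda^2 \wa, \qquad \| \wb (H(v) - H(u_l)) \|_{L^2} \lessapprox \Lambda^2 \| \wb u_h \|_{L^2}.
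\]
By (\ref{Csplit}), the pairing of $H(v) - H(u_l)$ with $\C$ is
\begin{equation}\label{pairing}
\lessapprox \Lambda^2 \| \wb u_h \|_{L^2}^2 + \Lambda \| g \|_{L^{2p}}^p.
\end{equation}

The part of $\C$ that is linear in $u_h$ is $P(F'(u_l) u_h) - F'(u_l) Pu_h$. Its Fourier transform vanishes for $|\xi| \leq \Lambda/2$, so it is orthogonal to $H(u_l)$. For the remaining part, use $PH(u_l) = H(u_l)$ and the second order Taylor bounds above. They show that the pairing of $H(u_l)$ with $\C$ also obeys (\ref{pairing}).

By (\ref{boot}), the time integral of (\ref{pairing}) is $\lessapprox \Lambda^{2 - 8/3} + \Lambda^{-2}$. $\Box$

\emph{Proof of lemma \ref{numerical}:} We have $r + \rho_1 + \dots + \rho_{i-1} \geq i\rho_i$. By concavity, adding $\rho_i$ to this sum increases $h$ by at most $((i+1)^{\alpha} - i^{\alpha}) h(\rho_i)$. The numbers $h(\rho_i)$ are nonincreasing. So, after summation by parts, it suffices to check that
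\[
(i+1)^{\alpha} - 1 \leq 0.46 \min(i, k+1), \qquad 1 \leq i \leq 2k.
\]
The bound by $0.46\,i$ follows from concavity and $2^{0.54} < 1.46$. It remains to show that $(2k+1)^{\alpha} - 1 \leq 0.46(k+1)$. This holds at $k = 4$, because $9^{0.54} < 3.3$. For $k \geq 4$, the left side has derivative at most $1.08 \cdot 9^{-0.46} < 0.4$ in $k$. $\Box$

\end{document}
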